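\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{ThA}{Theorem}
\renewcommand{\theThA}{\Alph{ThA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zt}{\Z[\tfrac1{10}]}
\newcommand{\Ga}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\e}{\mathbf e}
\newcommand{\bH}{\overline H}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cotor}{\operatorname{Cotor}}

\title{Planar arc systems and sharp Harer stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve the ranges of both stabilization maps in Harer's stability theorem. After inverting $10$, the new isomorphism ranges are best possible in every positive genus, for any number of boundary components and punctures. Integrally, we gain one degree in infinitely many genera. These results follow from a stronger one: secondary homological stability holds integrally with slope $1$, where the known slopes were $\frac34$ integrally and $\frac45$ rationally. The proof uses non-separating arcs to compute the stability Hopf algebra of the mapping class groups, which turns out to be an exterior algebra on two generators.
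\end{abstract}

\maketitle

\section{Introduction}

Write $\Ga^s_{g,r}$ for the mapping class group, relative to the boundary, of an oriented surface $S^s_{g,r}$ with genus $g$, $r\ge1$ boundary components and $s\ge 0$ punctures. Attaching a pair of pants along one or two circles gives homomorphisms
\[
\Ga^s_{g,r}\xrightarrow{\ \beta\ }\Ga^s_{g,r+1}\xrightarrow{\ \alpha\ }\Ga^s_{g+1,r}.
\]
Harer \cite{Har85} showed that both induce isomorphisms on $H_i$ for $g\gg i$, and the range was enlarged by Ivanov, Boldsen and Randal-Williams \cite{Iva89,Bol12,RW16}. The last two authors, and Harr--Vistrup--Wahl \cite[Thm A]{HVW}, all arrive at the following statement in integral homology:
\begin{equation}\label{eq:harer}
\begin{gathered}
\text{$\beta$ is split injective, and an isomorphism for $i\le\tfrac{2g}3$;}\\
\text{$\alpha$ is an epimorphism for $i\le\tfrac{2g+1}3$ and an isomorphism for $i\le\tfrac{2g-2}3$.}
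\end{gathered}
\end{equation}
Whether these two ranges can be improved individually is left open in \cite{HVW}. We prove the following.

\begin{ThA}\label{thm:A}
Let $g\ge0$, $r\ge1$ and $s\ge0$.
\begin{enumerate}
\item[(a)] The map $\beta\colon H_i(\Ga^s_{g,r};\Zt)\to H_i(\Ga^s_{g,r+1};\Zt)$ is an isomorphism for $i\le 2\lfloor\frac{g+1}3\rfloor$.
\item[(b)] The map $\alpha\colon H_i(\Ga^s_{g,r+1};\Zt)\to H_i(\Ga^s_{g+1,r};\Zt)$ is an isomorphism for $i\le\frac{2g}3$ and an epimorphism for $i\le2\lfloor\frac g3\rfloor+1$.
\item[(c)] If $g=3k$ with $k+1$ prime to $10$, then (b) holds with $\Z$ coefficients.
\item[(d)] If $g\ge1$, then neither map is an isomorphism, even rationally, in the first degree beyond the isomorphism range given in (a) and (b).
\end{enumerate}
\end{ThA}

The table shows the last degree in each range, followed in parentheses by the one from \eqref{eq:harer} when they differ.
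\[
\begin{array}{l|ccc}
 & g=3k & g=3k+1 & g=3k+2\\ \hline
\beta\text{ isomorphism} & 2k & 2k & 2k+2\ \ (2k+1)\\
\alpha\text{ isomorphism} & 2k\ \ (2k-1) & 2k & 2k+1\ \ (2k)\\
\alpha\text{ epimorphism} & 2k+1\ \ (2k) & 2k+1 & 2k+1
\end{array}
\]
For example, by (c) the group $H_4(\Ga^s_{g,r};\Z)$ is stable from genus $6$ on, rather than from genus $7$. Both $2$ and $5$ have to be inverted in (b), and some condition on $k$ is needed in (c); see Remark~\ref{rem:optimal}.

\subsection*{Secondary stability}
Galatius--Kupers--Randal-Williams \cite{GKRW} discovered that the relative homology of the genus stabilization $\alpha\beta$ is periodic in a range. Their secondary stabilization map $\varphi$ is an epimorphism for $d\le\frac{3g-1}4$ and an isomorphism for $d\le\frac{3g-5}4$; rationally their bounds are $\frac{4g-1}5$ and $\frac{4g-6}5$. This is the closest earlier work to ours, and the rational case of Theorem~\ref{thm:A}(b) can already be deduced from it. We raise the slope to $1$.

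\begin{ThA}\label{thm:B}
For all $r\ge1$ and $s\ge0$, the secondary stabilization map
\[
\varphi\colon H_{d-2}(\Ga^s_{g-3,r},\Ga^s_{g-4,r};\Z)\longrightarrow H_d(\Ga^s_{g,r},\Ga^s_{g-1,r};\Z)
\]
is an epimorphism for $d\le g-1$ and an isomorphism for $d\le g-2$.
\end{ThA}

Here groups of negative genus are understood to have zero homology. In \cite[Thm B]{GKRW}, the degree of the first non-zero rational relative homology group is found in every genus except $7$. It is shown there that $H_8(\Ga_{10,1},\Ga_{9,1};\Q)\neq0$, so Theorem~\ref{thm:B} supplies the missing case: $H_6(\Ga_{7,1},\Ga_{6,1};\Q)\ne0$.

\subsection*{The stability Hopf algebra}
Boundary connected sum makes $R=\bigoplus_gC_*(\Ga_{g,1})$ an $E_2$-algebra. The group $\Tor^R_{g,d}(\Z,\Z)$, in genus $g$ and total degree $d$, vanishes for $d<g$ by \cite{GKRW}. The diagonal groups
\[
\Delta_g=\Tor^R_{g,g}(\Z,\Z)
\]
are the coinvariants of the $E_1$-Steinberg modules. They form the \emph{stability Hopf algebra} of Randal-Williams \cite{RW25}, who showed that this object governs stability phenomena of slope less than $1$. Our main computation determines it.

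\begin{ThA}\label{thm:C}
The group $\Delta_g$ is $\Z$ for $g=0,1,3,4$ and is zero otherwise. The algebra $\Delta$ is exterior on generators of genus $1$ and $3$.
\end{ThA}

\subsection*{Planar arc systems}
To prove Theorem~\ref{thm:C}, we resolve the $R$-module indecomposables of $\bigoplus_gC_*(\Ga_{g,r})$ by Harer's complex of non-separating arcs. Only arc systems with a planar neighborhood contribute generators on the diagonal; these are essentially the ordered systems of \cite{Iva89,RW16}. Cutting along such a system creates many boundary components. We show that the diagonal classes of the cut surface are spanned by products, in which each boundary component carries either nothing or a certain class $y$ of genus $2$. Two families of relations then remove all but four generators.

\subsection*{Organization of the paper}
Section~\ref{sec:modules} describes the indecomposables and their products, and Section~\ref{sec:arcs} constructs the arc resolution. The diagonal is computed in Section~\ref{sec:diagonal}. Section~\ref{sec:stab} contains the proofs of the three theorems.

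\section{Modules and splitting posets}\label{sec:modules}

In this section we recall the framework of \cite{GKRW} and give a model for module indecomposables that is functorial in embeddings of surfaces.

\subsection{Notation and known results}
Surfaces are connected and oriented, with labeled boundary components, and have no punctures unless these are mentioned. The component labeled $0$ contains a marked interval $I$, which is used to form boundary connected sums $\natural$. This sum makes $R$ a differential graded algebra and $M^s_r=\bigoplus_gC_*(\Ga^s_{g,r})$ a left $R$-module. We write $M_r=M^0_r$.

All modules are graded by a non-negative genus, $H_{g,d}$ denotes homology in genus $g$ and degree $d$, and tensor products are derived. Performing the gluings on the last summand of $S_{g,1}\natural S^s_{0,r}$, we regard $\alpha$ and $\beta$ as module maps. Capping the new boundary component is a module map $\epsilon$ with $\epsilon\beta=\mathrm{id}$. On homology, $\alpha\beta$ is multiplication by the generator $\s\in H_{1,0}(R)$.

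Let $K$ be the cone of left multiplication by $\s$ on $R$. It is a right module, with maps $\iota\colon R\to K$ and $\partial\colon K\to R$. For a left module $M$ put
\[
\bH_{g,d}(M)=H_{g,d}(K\otimes_RM),\qquad Q_{g,d}(M)=H_{g,d}(\Z\otimes_RM).
\]
Thus $\bH_{g,d}(M^s_r)=H_d(\Ga^s_{g,r},\Ga^s_{g-1,r})$, and there is an exact sequence
\begin{equation}\label{eq:les}
H_{g-1,d}(M)\xrightarrow{\s}H_{g,d}(M)\xrightarrow{\iota}\bH_{g,d}(M)\xrightarrow{\partial}H_{g-1,d-1}(M)\xrightarrow{\s}H_{g,d-1}(M).
\end{equation}
The projection $K\to\Z$ to genus $0$ gives a natural map $q\colon\bH(M)\to Q(M)$. Filtering a right module $X$ by genus shows that
\begin{equation}\label{eq:filt}
\begin{gathered}
(X\otimes_RM)(g)\text{ has a finite filtration with quotients}\\
X(n)\otimes(\Z\otimes_RM)(g-n),\quad 0\le n\le g.
\end{gathered}
\end{equation}

\begin{theorem}[{\cite[Sec 3 and Thm B]{GKRW}}]\label{thm:GKRW}
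The product on $R$ extends to an $E_2$-structure, and $\Tor^R_{g,d}(\Z,\Z)=0$ for $d<g$. Moreover $H_{g,d}(K)=0$ for $3d<2g$, $H_{3k,2k}(K)\cong\Z$ for $k\geq 0$, and $H_{3k+1,2k+1}(K)\otimes\Q=0$ for $k\ge1$.
\end{theorem}

As $R$ is an $E_2$-algebra, its derived category of right modules is monoidal with unit $R$. Every class in $H(R)$ therefore acts on every right module, and commutes in the graded sense with all module maps.

We also use the first homology of mapping class groups \cite[Sec 5]{Kor02}. Write $\tau$ for the class of a non-separating Dehn twist and $t_i$ for that of the twist about the boundary component $i$. Then $H_1(\Ga_{1,r})$ is free on $\tau,t_1,\dots,t_{r-1}$, and $t_0+\dots+t_{r-1}=12\tau$. The group $H_1(\Ga_{2,r})$ is $\Z/10$, generated by $\tau$, with all $t_i=0$. For $g\ge3$ we have $H_1(\Ga_{g,r})=0$. As an element of $H(R)$, the symbol $\tau$ always means the class in $H_{1,1}(R)$. We write $x\in H_{0,1}(M^s_{r+1})$ for the twist about the boundary component created by $\beta$, so that $\alpha(x)=\tau\cdot 1$ and $\epsilon(x)=0$.

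\subsection{The splitting poset}
Let $F$ be a possibly punctured surface of genus $g$, with mapping class group $\Ga(F)$. Let $P(F)$ be the poset of isotopy classes of unpunctured subsurfaces $W\cong S_{h,1}$, $h\ge0$, that meet $\partial F$ in a subinterval of $I$, ordered by inclusion. Its minimum $0$ is the class of a disk. Define
\[
C(F)=C_*(P(F),P(F)\setminus\{0\}),\qquad Q_d(F)=H_d(\Ga(F);C(F)),
\]
so that $C_p(F)$ is free on the chains $0<W_1<\dots<W_p$.

Such a chain is determined by $p$ disjoint arcs. We use throughout the standard consequences of the contractibility of the components of spaces of arcs \cite{Gra73}. The stabilizer of a collection of disjoint arcs is the mapping class group of the cut surface, and isotopy classes of further disjoint arcs can be computed in the cut surface.

The orbit of a chain is given by the genera $g_1,\dots,g_p>0$ of its layers, and its stabilizer is $\Ga_{g_1,1}\times\dots\times\Ga_{g_p,1}\times\Ga(F\setminus W_p)$. Deleting $W_i$ joins two adjacent factors. By Shapiro's lemma, the homotopy orbits of $C(F)$ thus form the normalized bar construction, and
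\[
Q_d(S^s_{g,r})\cong Q_{g,d}(M^s_r).
\]
In the same way, the chains in $P(S_{g,1})$ that start at the minimum and end at the maximum compute $\Tor^R_{g,*}(\Z,\Z)$. This is the splitting complex of \cite{GKRW}.

\subsection{Products and gluing}\label{sec:products}
Consider an embedding $F_1\sqcup\dots\sqcup F_n\to F$ taking the marked intervals, in order, into $I$. Joining subsurfaces along a collar of $I$ gives an equivariant map of posets $\prod_i P(F_i)\to P(F)$, under which only $(0,\dots,0)$ goes to $0$. The Eilenberg--Zilber map then gives
\[
C(F_1)\otimes\dots\otimes C(F_n)\to C(F),\qquad Q_*(F_1)\otimes\dots\otimes Q_*(F_n)\to Q_*(F),
\]
compatibly with composition of embeddings. Since $\Ga(F)$ acts trivially on $Q_*(F)$, the second map depends only on the embedding up to label-preserving homeomorphisms of $F$ fixing $I$.

We may therefore write $Q^A_{g,d}$ for $Q_d$ of a surface of genus $g$ with boundary components labeled by $\{0\}\sqcup A$. Put
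\[
D^A_g=Q^A_{g,g},\qquad D_g=D_g^{\{1\}},\qquad [h]=\{1,\dots,h\}.
\]
Note that $D^A_0=\Z$, and that $Q^\emptyset_{g,*}=0$ for $g>0$ because $M_1=R$.

Boundary connected sum gives an associative product $Q^A\otimes Q^{A'}\to Q^{A\sqcup A'}$. Attaching a band between distinct components $i$ and $j$, away from $I$, gives a map $\alpha_{ij}$ that raises the genus by one and preserves the degree. We label the merged component $ij$, or $0$ if one of $i,j$ is $0$. Comparing the complements of embeddings, the classification of surfaces gives two rules.
\begin{itemize}
\item Left and right multiplication by $1\in D^{A'}_0$ agree. We omit such factors from the notation.
\item Gluing a surface to boundary components that belong to one factor of a product, or attaching a band from such a component to the component $0$, commutes with multiplication by the other factors.
\end{itemize}

\section{The arc resolution}\label{sec:arcs}

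In this section we express $\Delta_g$ and $D^A_g$ in terms of diagonal groups of simpler surfaces. Let $F$ have genus $g$, and fix a point $b_0\notin I$ on the component $0$. We choose a second point $b_1$ in one of three ways:
\begin{itemize}
\item[(1)] $F=S_{g,1}$, and $b_1\notin I$ is another boundary point;
\item[(2)] $F=S_{g,r}$ with $r\ge 2$, and $b_1$ lies on a component other than $0$;
\item[(p)] $F=S^1_{g,1}$, and $b_1$ is the puncture.
\end{itemize}
A \emph{system} $\e=(e_0,\dots,e_{n-1})$ is an isotopy class of $n\ge0$ arcs from $b_0$ to $b_1$, disjoint except at their ends, such that the cut surface $F_\e$ is connected. The non-empty systems are the simplices of a complex $\mathcal B(F)$.

\begin{theorem}[{\cite{Har85}; see \cite[Thm 4.8]{Wah13}}]\label{thm:arcs}
In case $(\nu)$, for $\nu=1,2$, the complex $\mathcal B(F)$ is $(2g+\nu-3)$-connected.
\end{theorem}

We index the arcs in clockwise order at $b_0$ and compare this with their anticlockwise order at $b_1$, so that parallel arcs have the same order at both ends. In case (1) we name the points so that $I$ is on the side preceding the first arc. In case (p) the order at $b_1$ is only cyclic. By the classification of surfaces, the order at $b_1$ determines the $\Ga(F)$-orbit of a system.

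A system is \emph{planar} if the two orders agree: as linear orders in case (1), and as cyclic orders in cases (2) and (p). In cases (1) and (p) there is at most one planar orbit for each $n$.

\begin{lemma}\label{lem:planar}
Let $\e$ have $n\ge1$ arcs, and let $F_\e$ have genus $g-h$. Then $h\le n$ in case (1), and $h\le n-1$ in cases (2) and (p). Equality holds exactly for planar systems. For these, the boundary components of $F_\e$ meeting the arcs can be labeled $0,\dots,h$ so that $e_m$ lies between $m$ and $m+1$, where $h+1$ is read as $0$. Each planar order occurs as soon as $g\ge h$.
\end{lemma}

\begin{proof}
A cut lowers the genus by one if its ends lie on the same boundary component, and preserves the genus otherwise. In cases (2) and (p) the first cut is of the second kind. This gives the inequalities. A non-planar system contains two arcs in case (1), or three arcs in the other cases, whose orders disagree. Cutting along these lowers the genus only by one, so the inequality is strict. For a planar system, consecutive arcs cobound a boundary component, and the Euler characteristic gives equality. Regluing a surface of genus $g-h$ with this boundary pattern proves existence.
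\end{proof}

Form the double complex of $\Ga(F)$-modules $T=T(F)$ with columns
\[
T_n=\bigoplus_{|\e|=n}C(F_\e),\qquad n\ge0,
\]
and horizontal differential $\sum(-1)^md_m$, where $d_m$ forgets $e_m$. We write $H^\Ga_*$ for the hyperhomology of $\Ga(F)$. Shapiro's lemma gives a spectral sequence
\begin{equation}\label{eq:ss}
E^1_{n,d}=\bigoplus_{\text{orbits of }\e,\ |\e|=n}Q_d(F_\e)\ \Longrightarrow\ H^\Ga_{n+d}(T).
\end{equation}
Omitting the column $n=0$ gives one converging to $H^\Ga_*(T/T_0)$.

\begin{proposition}\label{prop:resolution}
In case (1), $H^\Ga_g(T)\cong\Delta_g$. In case (2), the connecting map $H^\Ga_{d+1}(T/T_0)\to Q_d(F)$ is surjective for $d\le g$.
\end{proposition}

\begin{proof}
A basis element of $T$ is a chain $0=W_0<\dots<W_p$ together with a system in $F\setminus W_p$. Filter $T$ by the genus $h$ of $W_p$. The subsurfaces $W$ of genus $h$ form one orbit, with stabilizer $\Ga_{h,1}\times\Ga(F\setminus W)$. So the homotopy orbits of the $h$th filtration quotient are
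\[
(\Z\otimes_R\Z)(h)\ \otimes\ \big(\widetilde C_{*-1}\mathcal B(F\setminus W)\big)_{h\Ga(F\setminus W)}.
\]
By Theorems~\ref{thm:GKRW} and~\ref{thm:arcs}, this has homology only in degrees at least $h+2(g-h)+\nu-1$.

For $\nu=2$ this number is at least $g+1$. Hence $H_d^\Ga(T)=0$ for $d\le g$, which gives the claim. For $\nu=1$ it is at least $g+1$ unless $h=g$. In that case $F\setminus W$ is a disk, $\mathcal B(F\setminus W)$ is empty, and the quotient is $(\Z\otimes_R\Z)(g)$.
\end{proof}

\begin{corollary}\label{cor:vanishing}
For every possibly punctured surface $F$ of genus $g$, we have $Q_d(F)=0$ for $d<g$. Moreover $D_g\cong Q_g(S^1_{g,1})$.
\end{corollary}

\begin{proof}
Without punctures we use induction on $2g+r$, the case $r=1$ being clear. For $r\ge2$ we are in case (2). By Lemma~\ref{lem:planar} and induction, $E^1_{n,d}=0$ when $n\ge1$ and $n+d\le g$. Now apply Proposition~\ref{prop:resolution}.

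Let $F^\circ$ arise from $F$ by collapsing a component other than $0$ to a puncture, and suppose first that mapping classes fix each puncture. Then $P(F)=P(F^\circ)$, and $\Ga(F)$ is a central extension of $\Ga(F^\circ)$ by $\Z$. The Gysin sequence
\[
Q_{d-1}(F^\circ)\to Q_d(F)\to Q_d(F^\circ)\to Q_{d-2}(F^\circ)
\]
transfers the vanishing to $F^\circ$ by induction on $d$, and then gives $Q_g(F)\cong Q_g(F^\circ)$. The Hochschild--Serre spectral sequence extends the vanishing to the groups that permute the punctures.
\end{proof}

By this corollary and Lemma~\ref{lem:planar}, the first possibly non-zero total degree in \eqref{eq:ss} is $g$ in case (1). In cases (2) and (p), with the column $n=0$ omitted, it is $g+1$. We call this total degree the \emph{leading line}. Only planar systems contribute to it, and no differential leaves it.

\begin{corollary}\label{cor:generators}
Let $g\ge1$. In cases (1) and (p), the leading line consists of the groups $D^{[h]}_{g-h}$ for $1\le h\le g$, placed in column $h$ and $h+1$ respectively. The group $\Delta_g$ in case (1), and the group $D_g$ in case (p), has a finite filtration whose $h$th quotient is a quotient of $D^{[h]}_{g-h}/\operatorname{im}d^1$.
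\end{corollary}

\begin{proof}
The term $h=0$ is $D^\emptyset_g=0$. Case (1) now follows from Proposition~\ref{prop:resolution}. Collapsing a boundary component gives an equivariant map $T(S_{g,2})\to T(S^1_{g,1})$, compatible with the connecting maps. By Proposition~\ref{prop:resolution} and Corollary~\ref{cor:vanishing}, the connecting map $H^\Ga_{g+1}(T/T_0)\to Q_g(S^1_{g,1})\cong D_g$ is therefore surjective in case (p) as well.
\end{proof}

\begin{proposition}\label{prop:products}
The product $\bigoplus_{g_1+g_2=g}D^A_{g_1}\otimes D^{A'}_{g_2}\to D^{A\sqcup A'}_g$ is surjective.
\end{proposition}

\begin{proof}
We use induction on $2g+|A'|$, the case $A'=\emptyset$ being trivial. Let $F$ have genus $g$ and labels $A\sqcup A'$, and put $b_1$ on a component $a\in A'$. For each pair $(g_1,g_2)$ choose a decomposition $F=F_1\natural F_2$ with these genera, with labels $A$ and $A'$, and with $b_0,b_1\in F_2$. The products for $F_1\natural(F_2)_\e=F_\e$ give a map of double complexes
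\[
\bigoplus_{g_1+g_2=g}C(F_1)\otimes T(F_2)\longrightarrow T(F),
\]
which on each summand is equivariant for $\Ga(F_1)\times\Ga(F_2)$.

Omit the column $0$ and pass to homotopy orbits. Both spectral sequences then vanish below total degree $g+1$. In that degree, by the K\"unneth theorem, the map of $E^1$-pages is a sum over the planar orders of the products
\[
\bigoplus_{g_1+g_2=g}D^A_{g_1}\otimes D^{A''}_{g_2-h}\to D^{A\sqcup A''}_{g-h},\qquad A''=(A'\setminus\{a\})\sqcup[h].
\]
These are surjective by induction, as $2(g-h)+|A''|<2g+|A'|$. Hence the map to $H^\Ga_{g+1}(T/T_0)$ is surjective. The result follows from Proposition~\ref{prop:resolution} and the naturality of the connecting map.
\end{proof}

\section{Computing the diagonal}\label{sec:diagonal}

We first construct two classes $y$ and $w$ in low genus, and then use them to compute enough of the differential $d^1$ in Corollary~\ref{cor:generators}.

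\subsection{Two classes in low genus}

\begin{lemma}\label{lem:y}
We have $D_1=0$ and $D_2\cong\Z$. There is a generator $y$ of $D_2$ with the following property, where $y_i\in D_2^{\{i\}}$ denotes its copy with label $i$. If $z\in H_2(\Ga_{2,r},\Ga_{1,r})$ satisfies $\partial z=m\tau+\sum_{i\ne0}c_it_i$, then $q(z)=\sum_{i\neq 0} c_iy_i$.
\end{lemma}

\begin{proof}
Let $N$ be the cone of $\beta\colon R\to M_2$, so that $Q(N)=Q(M_2)$ in positive genus. Then $H_{*,0}(N)=0$, and $H_{*,1}(N)$ is free on $x$ and $\s x$. Let $J\subset K$ be the part of positive genus. Then $H_{*,0}(J)=0$, and $H_{*,1}(J)$ is a single $\Z$ in genus $1$. So the homology of $J\otimes_RN$ starts in degree $2$, with the group $H_{*,1}(J)\otimes_{\Z[\s]}H_{*,1}(N)$, which is concentrated in genus $1$. It follows that $q$ induces isomorphisms
\[
0=\bH_{1,1}(N)\cong D_1,\qquad\bH_{2,2}(N)\cong D_2.
\]
By Corollary~\ref{cor:generators} and the vanishing of $D_1$, the group $D_2$ is a quotient of $D_0^{[2]}=\Z$. On the other hand, $\partial\colon\bH_{2,2}(N)\to H_{1,1}(N)=\Z$ is surjective by \eqref{eq:les}. It is thus an isomorphism, and we let $y$ correspond to $\s x$.

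This proves the formula for $r=2$. In general, $q(z)$ is a linear combination of the $y_i$ by Proposition~\ref{prop:products}. Capping all components other than $0$ and $i$ preserves $y_i$, and kills the other $y_j$ because $D^\emptyset_2=0$. So the coefficient of $y_i$ is $c_i$.
\end{proof}

Let $S$ be a pair of pants with labels $0,i,j$. By the lantern relation, the class $t_i+t_j-t_0\in H_1(\Ga(S))$ dies in $H_1(\Ga(S_{1,1}\natural S))$. Choose $\tilde w\in H_2(\Ga_{1,3},\Ga_{0,3})$ with $\partial\tilde w=t_i+t_j-t_0$, and put
\[
w_{i,j}=q(\tilde w)\in Q^{\{i,j\}}_{1,2}.
\]

\begin{lemma}\label{lem:w}
Let $k\notin\{i,j\}$ be a label, possibly $0$. Then
\[
\alpha_{ij}(w_{i,j})=y_{ij},\qquad\alpha_{jk}(w_{i,j})=y_i,\qquad\alpha_{ki}(w_{i,j})=y_j.
\]
If $k\ne0$ and $D_4=0$, then also
\[
\alpha_{jk}(w_{i,j}\,y_k)=y_i\,y_{jk},\qquad\alpha_{ki}(y_k\,w_{i,j})=y_{ki}\,y_j.
\]
\end{lemma}

\begin{proof}
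Each of the first three operations comes from an embedding of $S$ in a surface of genus $1$. Such an embedding induces a module map, which commutes with $q$ and $\partial$. By Lemma~\ref{lem:y}, it suffices to compute the image of $t_i+t_j-t_0$. Under $\alpha_{ij}$, both $t_i$ and $t_j$ become $\tau$, and $t_0$ becomes $12\tau-t_{ij}$. The image is thus $t_{ij}-10\tau$. Under $\alpha_{jk}$, the boundary curves $j$ and $0$ of $S$ both become non-separating, so the image is $t_i$. The third case is symmetric.

For the last two formulas, write $\alpha_{jk}=\gamma\delta$. Here $\delta$ glues a pair of pants to the component $k$, creating components that we label $k$ and $m=jk$, and $\gamma$ joins $j$ to $k$ by an annulus. The class $\delta(y_k)$ is a combination of $y_k$ and $y_m$ by Proposition~\ref{prop:products}. Capping either new component undoes $\delta$, so $\delta(y_k)=y_k+y_m$. Hence
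\[
\alpha_{jk}(w_{i,j}\,y_k)=\gamma(w_{i,j}\,y_k)+\gamma(w_{i,j})\,y_m.
\]
The first term comes from $D^{\{i\}}_4=0$. In the second, $\gamma$ is $\alpha_{jk}$ followed by capping the merged component, so $\gamma(w_{i,j})=y_i$. The remaining formula is proved in the same way, with the factors in the opposite order.
\end{proof}

\subsection{Two families of relations}
For $U\subset[h]$, let $y_U\in D^{[h]}_{2|U|}$ be the product of the $y_u$, $u\in U$, in increasing order. It lies on the leading line for the genus $g=h+2|U|$.

\begin{lemma}\label{lem:relations}
In cases (1) and (p), the class $y_U$ is in the image of $d^1$ under either of the following hypotheses.
\begin{enumerate}
\item[(a)] $U$ contains an element $i$, with $i<h$ in case (1); and $D_4=0$ if $|U|\ge2$.
\item[(b)] $2\notin U$; and $h\ge2$ in case (1), or $h\ge3$ in case (p).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the planar system with one more arc, whose cut surface has labels $0,\dots,h+1$. Its face $d_m$ induces $\alpha_{m,m+1}$ followed by renumbering; in case (p) the last face joins $h+1$ to $0$. The hypothesis on $i$ ensures that $d_{i-1}$, $d_i$ and $d_{i+1}$ all occur. Consider the class
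\[
z=\Big(\prod_{u\in U,\,u<i}y_u\Big)\,w_{i,i+1}\,\Big(\prod_{u\in U,\,u>i}y_{u+1}\Big)\in Q^{[h+1]}_{2|U|-1,\,2|U|}.
\]
By Lemma~\ref{lem:w} and the rules of Section~\ref{sec:products}, each of $d_{i-1}$, $d_i$ and $d_{i+1}$ takes $z$ to $y_U$.

Any other face attaches a band to a factor of $z$ that does not involve $w_{i,i+1}$, namely the one belonging to two consecutive labels, or to a single label that is joined to $0$. This factor has degree equal to its genus. The band raises the genus and not the degree, so the result is zero by Corollary~\ref{cor:vanishing}. Thus
\[
d^1z=\pm(y_U-y_U+y_U)=\pm y_U.
\]

(b) Let $\e$ be the planar system with labels $0,\dots,h$. In $F_\e$, choose an arc $f$ from the copy of $b_0$ on the component $2$ to the copy of $b_1$ on the component $0$. It joins distinct components, so $\e\cup f$ is a system. Its orders at $b_0$ and $b_1$ are
\[
e_0,e_1,f,e_2,\dots\qquad\text{and}\qquad f,e_0,e_1,e_2,\dots.
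\]
After deleting any $e_m$, one of $e_0,e_1$ remains, so the linear orders still disagree. In case (p) one of $e_2,\dots,e_h$ also remains, since $h\ge3$, so the cyclic orders disagree too. Hence $\e$ is the only planar face of $\e\cup f$.

Non-planar systems contribute nothing to the leading line. On the summand of $\e\cup f$, the differential is therefore, up to sign, the map induced by $F_{\e\cup f}\subset F_\e$. This is multiplication by $1\in D_0^{\{2\}}$, whose image contains $y_U$ when $2\notin U$.
\end{proof}

\begin{theorem}\label{thm:diagonal}
The group $D^{[h]}_g$ is spanned by the $y_U$ with $2|U|=g$. The group $\Delta_g$ is cyclic for $g=0,1,3,4$ and zero otherwise.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:products} and Lemma~\ref{lem:y}, the first statement follows once $D_g=0$ for $g\ge3$. We prove this by induction on $g$, using case (p) of Corollary~\ref{cor:generators}. By induction and Proposition~\ref{prop:products}, the leading line is spanned by the $y_U$ with $U\subset[h]$, $h\ge1$ and $h+2|U|=g$. If $U$ is empty, then $h\ge3$ and Lemma~\ref{lem:relations}(b) applies. Otherwise Lemma~\ref{lem:relations}(a) applies, because $|U|\ge2$ forces $g\ge5$, and then $D_4=0$ is already known.

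Now use case (1), with $g\geq 1$. By Lemma~\ref{lem:relations}, the class $y_U$ can survive only if $U\subset\{h\}$, and either $h=1$ or $2\in U$. This leaves
\[
(h,U)=(1,\emptyset),\quad(1,\{1\}),\quad(2,\{2\}),
\]
of genus $1$, $3$ and $4$ respectively. Finally $\Delta_0=\Z$.
\end{proof}

\section{Homological stability}\label{sec:stab}

\subsection{The secondary stability theorem}
We identify homology classes of a right module with maps from $R$ in the derived category. Let $\mu$ generate $H_{3,2}(K)\cong\Z$. As $H_{4,2}(K)=0$, it extends to a map $\varphi\colon K\to K$ of bidegree $(3,2)$ with $\varphi\iota=\mu$. Up to exchanging left and right, this is the secondary stabilization map of \cite{GKRW}. Any choice of extension will do.

\begin{theorem}\label{thm:secondary}
Take coefficients in a subring $\Lambda\subset\Q$. Let $\varphi\colon K\to K$ be a module map such that $\varphi\iota$ generates $H_{3,2}(K)\cong\Lambda$. Then its cone satisfies $H_{g,d}(K/\varphi)=0$ for $d<g$.

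Consequently, if $M$ is a left module with $Q_{g,d}(M)=0$ for $d<g-c$, then $\varphi\colon\bH_{g-3,d-2}(M)\to\bH_{g,d}(M)$ is surjective for $d\le g-c-1$ and bijective for $d\le g-c-2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B} from Theorem~\ref{thm:secondary}]
By Corollary~\ref{cor:vanishing} we may take $M=M^s_r$ and $c=0$.
\end{proof}

To prove Theorem~\ref{thm:secondary} we work over a field $\Bbbk$. The $E_2$-structure makes the coalgebra $B=\Tor^R(\Bbbk,\Bbbk)$ a connected bigraded Hopf algebra, see \cite{RW25}. Its diagonal is the sub-Hopf algebra $\Delta_\Bbbk=\Delta\otimes\Bbbk$. For a right module $X$, the group $V(X)=\Tor^R(X,\Bbbk)$ is a right $B$-comodule. The next lemma is an instance of the principle of \cite{RW25} that $\Delta_\Bbbk$ controls stability.

\begin{lemma}\label{lem:hopf}
Suppose that a module map $X\to\Bbbk$ takes $V(X)$ isomorphically onto $\Delta_\Bbbk\subset B$ in genus at most $n$. Then $H_{g,d}(X)=0$ for $d<g\le n$.
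\end{lemma}

\begin{proof}
The cobar construction on the bar construction of $X$ recovers $X$. This gives a spectral sequence, finite in each genus,
\[
\Cotor^p_B(V(X),\Bbbk)_{g,d}\ \Longrightarrow\ H_{g,d-p}(X).
\]
In genus at most $n$ we may replace $V(X)$ by $\Delta_\Bbbk$.

Let $L=B\otimes_{\Delta_\Bbbk}\Bbbk$, a quotient coalgebra of $B$. Since $B$ vanishes below the diagonal, the projection $B\to\Delta_\Bbbk$ is a map of Hopf algebras. By the structure theorem for Hopf modules (compare \cite[Thm 4.4]{MM65}), the composite $B\to B\otimes B\to L\otimes\Delta_\Bbbk$ is an isomorphism of left $L$-comodules. So $B$ is cofree over $L$ and $\Delta_\Bbbk=\Bbbk\mathbin{\square_L}B$. Change of rings gives
\[
\Cotor_B(\Delta_\Bbbk,\Bbbk)\cong\Cotor_L(\Bbbk,\Bbbk).
\]
Apart from its unit, $L$ lies in bidegrees with $d\ge g+1$. The cobar complex then shows that $\Cotor^p_L(\Bbbk,\Bbbk)_{g,d}=0$ for $d-p<g$.
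\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:secondary} and~\ref{thm:C}]
Put $X=K/\varphi$. Its homology is finitely generated in each bidegree, so it suffices to prove the vanishing over each field $\Bbbk$ that is a $\Lambda$-algebra. The space $V(X)$ has a basis $c_0,c_1,c_3,c_4$, with $c_g$ in bidegree $(g,g)$, given by the four cells of $X$. Let $\theta\colon V(X)\to\Delta_\Bbbk$ be induced by the projection to genus $0$. We show that $\theta$ is an isomorphism.

The part $X_{>0}$ of positive genus has no homology for $d<g\le3$, by Theorem~\ref{thm:GKRW} and the assumption on $\varphi$. By \eqref{eq:filt}, the same holds for $V(X_{>0})$. So $\theta$ is surjective in genus at most $3$. Since $\Delta_1=H_0(\Ga_{1,1})=\Z$, we get $\theta(c_1)\ne0$.

If $\Delta_3\otimes\Bbbk$ were zero, then $V(K)\to\Delta_\Bbbk$ would be an isomorphism in genus at most $3$. Lemma~\ref{lem:hopf} would give $H_{3,2}(K\otimes\Bbbk)=0$, contradicting Theorem~\ref{thm:GKRW}. Hence $\theta(c_3)\ne0$.

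The connecting map $X\to K$ takes $c_3,c_4$ to $c_0,c_1$, up to sign. So the component of the coaction on $c_4$ in genera $(3,1)$ is $\pm c_3\otimes\theta(c_1)$. The coproduct of $\theta(c_4)$ therefore has the non-zero component $\pm\theta(c_3)\otimes\theta(c_1)$, and $\theta(c_4)\ne0$.

By Theorem~\ref{thm:diagonal}, $\theta$ is an isomorphism, and Lemma~\ref{lem:hopf} gives the vanishing for $X$. By \eqref{eq:filt}, $H_{g,d}(X\otimes_RM)=0$ for $d<g-c$, which is the second statement.

We have also shown that the cyclic groups $\Delta_1$, $\Delta_3$ and $\Delta_4$ are non-zero modulo every prime, so they are infinite. Generators of $\Delta_1$ and $\Delta_3$ are primitive and square to zero, as $\Delta_2=\Delta_6=0$. Their product has non-zero coproduct modulo every prime, so it generates $\Delta_4$.
\end{proof}

\subsection{The two stabilization maps}

\begin{lemma}\label{lem:edge}
Let $M=M^s_r$, and let $\varphi$ be as in Theorem~\ref{thm:secondary}. Then $\bH_{g,d}(M)=0$ for $3d<2g$. The groups $\bH_{3k,2k}(M)$ and $\bH_{3k+1,2k+1}(M)$ are generated by $\varphi^k\iota(1)$ and $\tau\varphi^k\iota(1)$ respectively.
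\end{lemma}

\begin{proof}
If $3d\le2g+1$ and $g\ge2$, then $d<g$, so $\varphi$ maps onto $\bH_{g,d}(M)$. As $\varphi$ preserves $3d-2g$, we are reduced to $g\le1$. There the claim follows from \eqref{eq:filt} and Corollary~\ref{cor:vanishing}.
\end{proof}

Since $\partial\mu\in H_{2,1}(R)=\Z/10$, there is a class $\lambda\in H_{3,2}(R)$ with $\iota(\lambda)=10\mu$. When $10$ is inverted we take $\varphi$ to be multiplication by $\lambda$, as in \cite{GKRW} up to a unit. It commutes with the maps in \eqref{eq:les}.

\begin{proof}[Proof of Theorem~\ref{thm:A}(a)]
The coefficients are $\Zt$. The fibrations $B\Ga_{g,r+s}\to B\Ga^s_{g,r}\to B(SO(2)\wr\Sigma_s)$ are compatible with $\beta$, so the relative Serre spectral sequence reduces us to $s=0$. Let $N$ be the cone of the split injection $\beta\colon M_r\to M_{r+1}$. By \eqref{eq:harer}, $H_{g,d}(N)=0$ for $3d\le2g$, and it remains to show that $H_{3k+2,2k+2}(N)=0$.

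We have $Q_{g,d}(N)=0$ for $d<g$. So \eqref{eq:les} and Theorem~\ref{thm:secondary} give
\[
H_{3k+2,2k+2}(N)=\partial\,\bH_{3k+3,2k+3}(N)=\lambda^k\,\partial\,\bH_{3,3}(N).
\]

Let $X'$ be the cone of $\tau$ acting on $K/\lambda$. Its homology vanishes for $d<g$ and in bidegree $(1,1)$. By Theorem~\ref{thm:diagonal}, $Q_{g,g}(N)=0$ for $g=0,1,3$. Hence \eqref{eq:filt} gives $H_{3,3}(X'\otimes_RN)=0$. Since $K/\lambda$ agrees with $K$ in genus less than $3$, this implies
\[
\bH_{3,3}(N)=\lambda\,\bH_{0,1}(N)+\tau\,\bH_{2,2}(N).
\]
The map $\partial$ vanishes on the first summand, as it vanishes in genus $0$. It takes the second into $\tau H_{1,1}(N)$, which is generated by $\tau\s x$. This class is zero, because $10\s\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(b)]
Let $M=M^s_r$, with coefficients in $\Zt$. By Lemma~\ref{lem:edge}, each group $\bH_{g,d}(M)$ with $3d\le2g+1$ is zero, or generated by $\iota(\lambda^k\cdot 1)$, or generated by $\iota(\lambda^k\tau\cdot 1)=\iota\alpha(\lambda^kx)$. In particular $\partial$ vanishes on it. So $\s=\alpha\beta$ is injective on $H_{g,i}(M)$ for $3i\le2g$. In this range $\beta$ is bijective, and hence $\alpha$ is injective.

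For $i\le2\lfloor g/3\rfloor+1$, the group $\bH_{g+1,i}(M)$ is zero unless $(g,i)=(3k,2k+1)$, so $\iota\alpha$ maps onto it. The kernel of $\iota$ is the image of $\alpha\beta$. Thus $\alpha$ is surjective.
\end{proof}

Integrally, $\varphi$ does not commute with $\partial$. We measure the failure by a calculation modeled on those for self-maps of Moore spectra \cite{Tod71}.

Let $\tilde K$ be the cone of $\s^2$, with maps $\tilde\iota\colon R\to\tilde K$ and $\tilde\partial\colon\tilde K\to R$. There is a map $\pi\colon\tilde K\to K$ with $\pi\tilde\iota=\iota$ and $\partial\pi=\s\tilde\partial$. Since $\s^2x=0$ in $H_1(\Ga_{2,2})$, we can choose $\tilde y\in H_{2,2}(\tilde K\otimes_RM_2)$ with $\tilde\partial\tilde y=x$. Put
\[
\tilde\mu=\alpha(\tilde y)\in H_{3,2}(\tilde K),\qquad\text{so that}\quad\tilde\partial\tilde\mu=\tau.
\]
Write $\pi\tilde\mu=a\mu$ with $a\in\Z$. Then $a\,\partial\mu=\s\tau$ generates $\Z/10$, so $a$ is prime to $10$. By Theorem~\ref{thm:GKRW} we have $H_{5,2}(\tilde K)=0$, so $\tilde\mu$ extends to a map $\tilde\varphi\colon\tilde K\to\tilde K$ with $\tilde\varphi\tilde\iota=\tilde\mu$.

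\begin{lemma}\label{lem:leibniz}
For $k\ge0$ we have $\iota\tilde\partial\tilde\varphi^k\tilde\mu=n_k\,\tau\varphi^k\iota$, for an integer $n_k\equiv(k+1)a^k\pmod{10}$.
\end{lemma}

\begin{proof}
A map out of $\tilde K$ of bidegree $(g,d)$ that vanishes on $\tilde\iota$ has the form $z\tilde\partial$, for a class $z$ of bidegree $(g+2,d+1)$ that is unique modulo multiples of $\s^2$. Both $\pi\tilde\varphi-a\varphi\pi$ and $\iota\tilde\partial\tilde\varphi-\tau\pi$ vanish on $\tilde\iota$. Since $H_{5,3}(K)=0$ and $H_{3,2}(K)=\Z\mu$, we get
\[
\pi\tilde\varphi=a\,\varphi\pi,\qquad\iota\tilde\partial\tilde\varphi=\tau\pi+b\,\varphi\iota\tilde\partial
\]
for some $b\in\Z$.

Apply $\partial$ to the second equation. As $\partial\iota=0$ and $\partial\tau=-\tau\partial$, this gives $(b\,\partial\mu-\s\tau)\tilde\partial=0$. Since $H_{0,1}(R)=0$, it follows that $b\,\partial\mu=\s\tau$, and so $b\equiv a\pmod{10}$. The two equations now give the lemma by induction, with $n_0=1$ and $n_k=a^k+b\,n_{k-1}$.
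\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(c)]
By \eqref{eq:harer} and the proof of (b), it suffices to show that
\[
\iota\alpha\colon H_{3k,2k+1}(M^s_{r+1})\to\bH_{3k+1,2k+1}(M^s_r)
\]
is surjective. By Lemma~\ref{lem:edge}, its cokernel is cyclic, generated by $\tau\varphi^k\iota(1)$. By the proof of (b), the cokernel is killed by a power of $10$.

The class $\tilde\partial\tilde\varphi^k\tilde y\in H_{3k,2k+1}(M_2)$ is taken by $\iota\alpha$ to $\iota\tilde\partial\tilde\varphi^k\tilde\mu=n_k\,\tau\varphi^k\iota(1)$. Taking the boundary connected sum with $S^s_{0,r}$, we see that $n_k$ kills the cokernel for all $r$ and $s$. If $k+1$ is prime to $10$, then so is $n_k$, and the cokernel is zero.
\end{proof}

\subsection{Optimality of the ranges}
In the next two proofs the coefficients are rational.

\begin{lemma}\label{lem:nonzero}
If $g\geq 0$ and $g\in\{3k-1,3k,3k+1\}$, then $\beta\colon H_{2k+1}(\Ga^s_{g,r})\to H_{2k+1}(\Ga^s_{g,r+1})$ is not surjective.
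\end{lemma}

\begin{proof}
The map for $(r,s)=(1,0)$ is a retract of the general one, so we treat that case. Let $N$ be the cone of $\beta\colon R\to M_2$, and identify $H(N)$ with $\ker\epsilon$.

The class $y'=\pi\tilde y\in\bH_{2,2}(M_2)$ satisfies $\partial y'=\s x$ and $\alpha y'=a\mu$. Suppose that $\lambda^k\s x=0$. By \eqref{eq:les} and Theorem~\ref{thm:A}(a), we could write $\lambda^ky'=\iota\beta(z)$. Then $a\lambda^k\mu=\iota(\s z)=0$. But $\lambda^k\mu$ generates $H_{3k+3,2k+2}(K)\cong\Q$, by Lemma~\ref{lem:edge} and Theorem~\ref{thm:GKRW}. So $\lambda^k\s x$ and $\lambda^kx$ are non-zero in $H(N)$, which settles $g=3k+1$ and $g=3k$.

For $g=3k-1$, note that \eqref{eq:harer} and Theorem~\ref{thm:secondary} give
\[
H_{4,3}(N)=\partial\,\bH_{5,4}(N)=\lambda\,\partial\,\bH_{2,2}(N)=\Q\,\lambda\s x.
\]
It suffices to find $u\in H_{2,3}(N)$ with $\s^2u\ne0$. Indeed, $\s^2\lambda^{k-1}u$ is then a non-zero multiple of $\lambda^k\s x$, so $\lambda^{k-1}u\ne0$.

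We use the relation $\mathcal R^2_{4,(1)}=0$ of \cite[Thm 1]{PPZ}. On the moduli space of smooth pointed curves of genus $4$, with the $\kappa_i$ pulled back from $\mathcal M_4$, it says that the part of complex degree $2$ of $\exp(60\kappa_1-25920\kappa_2)(1+144\psi-51840\psi^2)$ vanishes. That is,
\[
24\,\psi(6\psi-\kappa_1)=5\kappa_1^2-72\kappa_2.
\]
Pull this back to $\Ga^1_{4,1}$, where $\pm\psi$ is the Euler class of the central extension $\Ga_{4,2}\to\Ga^1_{4,1}$. The right side comes from the retract $\Ga_{4,1}\subset\Ga^1_{4,1}$, on which $\psi$ vanishes. So both sides are zero. By the Gysin sequence, $6\psi-\kappa_1$ therefore vanishes on the kernel of the transfer $H_2(\Ga^1_{4,1})\to H_3(\Ga_{4,2})$.

Since the boundary twist is zero in $H_1(\Ga_{2,2})$, there is a class $v\in H_2(\Ga^1_{2,1})$ with $\psi(v)\ne0$. We have $\kappa_1(\s^2v)=0$, because $H_2(\Ga_{2,1};\Q)=0$ (see \cite{BBK}). So the transfer of $\s^2v$ is non-zero. The transfer $u$ of $v$ lies in $\ker\epsilon$ and satisfies $\s^2u\ne0$.
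\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(d)]
For $\beta$ this is Lemma~\ref{lem:nonzero}.

Let $g=3k+1$, or $g=3k$ with $k\ge1$. Then $\bH_{g+1,2k+1}(M^s_r)=0$, by Lemma~\ref{lem:edge} and Theorem~\ref{thm:GKRW}. So in degree $2k+1$ the composite $\alpha\beta$ is surjective while $\beta$ is not, and $\alpha$ cannot be injective.

Let $g=3k+2$. In degree $2k+2$, the maps $\alpha$ and $\alpha\beta$ have the same image by (a). This image does not contain $\lambda^{k+1}\cdot 1$, since $\iota(\lambda^{k+1})\neq0$ and $R$ is a retract of $M^s_r$.
\end{proof}

\begin{remark}[What remains open]\label{rem:optimal}
The map $\alpha\colon H_1(\Ga_{2,2};\Z)\to H_1(\Ga_{3,1};\Z)$ is $\Z/10\to0$, so both primes must be inverted in Theorem~\ref{thm:A}(b). The conclusion of (c) fails for $k=1$, since $H_2(\Ga_{3,1};\Z)\cong\Z\oplus\Z/2$ and $H_2(\Ga_{4,1};\Z)\cong\Z$; see \cite{BBK} and the references there. We have not determined the exact ranges at the primes $2$ and $5$ in every genus.

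The epimorphism range in Theorem~\ref{thm:B} cannot be raised by a constant, since $H_4(\Ga_{4,1},\Ga_{3,1};\Q)\ne0=H_2(\Ga_{1,1},\Ga_{0,1};\Q)$ by \cite[Thm B]{GKRW}. We do not prove that the slope $1$ is asymptotically optimal.
\end{remark}

\begin{thebibliography}{GKRW19}

\bibitem[BBK22]{BBK} C.-F. B\"odigheimer, F. Boes and F. Kranhold, \emph{Computations in the unstable homology of moduli spaces of Riemann surfaces}, arXiv:2209.08148.

\bibitem[Bol12]{Bol12} S. K. Boldsen, \emph{Improved homological stability for the mapping class group with integral or twisted coefficients}, Math. Z. \textbf{270} (2012), 297--329.

\bibitem[GKRW19]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES \textbf{130} (2019), 1--61.

\bibitem[Gra73]{Gra73} A. Gramain, \emph{Le type d'homotopie du groupe des diff\'eomorphismes d'une surface compacte}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 53--66.

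\bibitem[Har85]{Har85} J. L. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985), 215--249.

\bibitem[HVW24]{HVW} O. Harr, M. Vistrup and N. Wahl, \emph{Disordered arcs and Harer stability}, Higher Structures \textbf{8} (2024), no.~1; arXiv:2211.03858.

\bibitem[Iva89]{Iva89} N. V. Ivanov, \emph{Stabilization of the homology of Teichm\"uller modular groups}, Algebra i Analiz \textbf{1} (1989), 110--126.

\bibitem[Kor02]{Kor02} M. Korkmaz, \emph{Low-dimensional homology groups of mapping class groups: a survey}, Turkish J. Math. \textbf{26} (2002), 101--114.

\bibitem[MM65]{MM65} J. W. Milnor and J. C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[PPZ15]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015), 279--309.

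\bibitem[RW16]{RW16} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. \textbf{18} (2016), 1--81.

\bibitem[RW25]{RW25} O. Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

\bibitem[Tod71]{Tod71} H. Toda, \emph{Algebra of stable homotopy of $Z_p$-spaces and applications}, J. Math. Kyoto Univ. \textbf{11} (1971), 197--251.

\bibitem[Wah13]{Wah13} N. Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of Moduli, Vol.~III, International Press, 2013, 547--583.

\end{thebibliography}
\end{document}
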